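\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\Ha}{\mathcal{H}^1}
\newcommand{\n}{\mathbf{n}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Analytic capacity is a Choquet capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that outer analytic capacity is continuous along bounded increasing sequences of arbitrary plane sets. Hence inner and outer analytic capacity coincide on bounded Borel sets, with no multiplicative constant.
As applications we show that analytic capacity equals Cauchy capacity for every compact set, and that a bounded Borel set of $\sigma$-finite length has exactly the capacity of its rectifiable part.
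\end{abstract}

\maketitle

\section{Introduction}

The analytic capacity of a compact set $K\subset\C$ is $\gamma(K):=\sup|f'(\infty)|$, where $f$ ranges over the analytic functions on $\C\setminus K$ with $|f|\le1$ and $f(\infty)=0$, and $f'(\infty):=\lim_{z\to\infty}zf(z)$. An arbitrary set $E\subset\C$ has an inner and an outer analytic capacity,
\begin{align*}
\gamma(E)&:=\sup\{\gamma(K):K\subset E\text{ compact}\},\\
\gamma^*(E)&:=\inf\{\gamma(U):U\supset E\text{ open}\}.
\end{align*}
By normal families these agree on compact sets. The only axiom of a Choquet capacity which is not evident for $\gamma^*$ is therefore continuity along increasing sequences.

Questions on the behaviour of $\gamma$ as a set function go back to the work of Vitushkin \cite{vitushkin} and Davie \cite{davie-cap} on rational approximation. The main general result is Tolsa's theorem \cite{tolsa-acta}, which describes $\gamma$ by positive measures up to an absolute constant $C$. It yields $\gamma(\bigcup_nE_n)\le C\lim_n\gamma(E_n)$ for increasing Borel sets. To our knowledge it has been open whether one can take $C=1$, even if the sets and their union are compact, and whether $\gamma=\gamma^*$ on bounded Borel sets. We answer both questions.

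\begin{theorem}\label{thm:main}
Let $E_1\subset E_2\subset\cdots$ be arbitrary subsets of $\C$ with bounded union. Then
\[\gamma^*\Big(\bigcup_nE_n\Big)=\lim_n\gamma^*(E_n).\]
Moreover, $\gamma(E)=\gamma^*(E)$ for every bounded Suslin set $E$, in particular for every bounded Borel set.
\end{theorem}

For the inner capacity this has the following consequence.

\begin{corollary}\label{cor:inner}
If $(E_n)$ is an increasing sequence of Suslin sets, for instance compact sets, with bounded union $E$, then $\gamma(E_n)\uparrow\gamma(E)$.
\end{corollary}

The theorem can also be read as a duality. For a finite complex measure $\nu$ with total variation $\|\nu\|$, let $\Ca\nu(z):=\int(z-w)^{-1}\,d\nu(w)$ be its Cauchy transform.

\begin{corollary}\label{cor:dual}
For every bounded Suslin set $E$ one has
\[\gamma(E)=\inf\{\|\nu\|:\Ca\nu=1\text{ a.e.\ on an open set containing }E\}.\]
\end{corollary}

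We follow the strategy by which Bartl and Kupper \cite{bk} prove their pointwise bipolar theorem. They consider the least cost of hedging a function with elements of a convex set. Stability of that set under limits makes the cost continuous from below, and Choquet's theorem \cite{choquet} extends the duality to Borel data. For us, a hedge of $E$ is a function $h=1+\Ca\nu$ which vanishes near $E$, and its cost is $\|\nu\|$. That the least cost is $\gamma^*(E)$ is a form of the classical duality for analytic capacity, see \cite{garnett}. However, these hedges are complex valued, so there is no $\liminf$, and a limit of hedges need not vanish on $E$. Our main task is to find a substitute for the $\liminf$-closedness in \cite{bk}.

This is done in two steps. We first show that a limit $h$ of hedges vanishes on $E$, in the mean, outside a rectifiable set and a set of outer capacity zero. Along the rectifiable set, the limiting cost pays for the values of $h$ on each of the two sides. In the second step we cut the plane along this set and assign boundary values to the bounded analytic functions which compete for $\gamma^*(E)$. Tolsa's theorem shows that the boundary value map has norm at most $C$. The map is multiplicative, so its norm is at most one.

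Several ingredients are borrowed. Removing a constant by taking powers is the idea of Davie's theorem on bounded approximation by functions continuous up to the boundary \cite{davie-lim}, see also \cite{dgg}. Lemma \ref{lem:scheme} is a version of Vitushkin's scheme \cite{vitushkin}, and Lemma \ref{lem:sides} uses the dualization of weak type estimates of Davie and {\O}ksendal \cite{do}. Tolsa's theorem has been combined with one-sided limits of Cauchy transforms in the theory of approximation in the mean \cite{ars,cy}. A two-sided cost also appears in the relaxation of thin obstacle problems for functions of bounded variation \cite{cdlp}.

We give two applications. The first concerns the Cauchy capacity $\gamma_c(K)$, which is defined like $\gamma(K)$ but with $f$ restricted to Cauchy transforms of complex measures on $K$. Whether $\gamma_c=\gamma$ is a question attributed to Murai, see Younsi \cite{younsi}. Equality is classical for sets of finite length and is proved in \cite{younsi} under other geometric hypotheses, while \cite{tolsa-acta} gives $\gamma\le C\gamma_c$. We prove equality for all compact sets. The second application is an exact form of David's theorem \cite{david} on purely unrectifiable sets.

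Section \ref{sec:closed} contains the closedness result and Section \ref{sec:proof} the proof of Theorem \ref{thm:main}. The applications are in Section \ref{sec:cauchy} and Section \ref{sec:null}.

\section{A closedness result for limits of hedges}\label{sec:closed}

Measures are finite complex Borel measures on $\C$, except for area $dA$ and length $\Ha$. The spaces $L^p$ and the term ``a.e.'' refer to area unless stated otherwise, and we write $\Ca\psi$ for $\Ca(\psi\,dA)$. The letters $C,c$ denote positive absolute constants. Discs $B=B(z,r)$ are open and $r(B)$ is the radius. A Lipschitz graph may be rotated.

Put $D:=\pi^{-1}\bar\partial$, so that $D\Ca\nu=\nu$ as distributions. The notation $|Du|\le\sigma$ includes the assertion that $Du$ is a measure. For $u\in L^1_{\rm loc}$ define the Borel function
\[u^\sharp(z):=\limsup_{r\to0}\frac1{\pi r^2}\int_{B(z,r)}|u|\,dA.\]
The curvature of a positive measure is $c^2(\mu):=\iiint R(x,y,z)^{-2}\,d\mu\,d\mu\,d\mu$, where $R(x,y,z)$ is the circumradius. We say that $\mu$ has linear growth if $\mu(B)\le r(B)$ for all discs. Let $\Ca_r\nu(z):=\int_{|z-w|\ge r}(z-w)^{-1}d\nu(w)$. We use the following known results.

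\begin{enumerate}[(A)]
\item (Tolsa \cite{tolsa-acta,tolsa-book}.) For compact $K$, the capacity $\gamma(K)$ is comparable, with absolute constants, to the supremum of $\|\mu\|$ over positive measures on $K$ with $\|\Ca\mu\|_\infty\le1$. It is also comparable to the supremum of $\|\mu\|$ over positive measures on $K$ with linear growth and $c^2(\mu)\le\|\mu\|$.
\item (Tolsa \cite{tolsa-acta}.) $\gamma(\bigcup_nS_n)\le C\sum_n\gamma(S_n)$ for Borel sets. Passing to open supersets gives the same for $\gamma^*$ and arbitrary sets.
\item (Tolsa \cite[Chapters 4 and 6]{tolsa-book}.) $\gamma(\{\sup_r|\Ca_r\nu|>\lambda\})\le C\|\nu\|/\lambda$.
\item (David and L\'eger \cite{leger}.) A Borel set $S$ with $\Ha(S)<\infty$ and $c^2(\Ha|_S)<\infty$ is covered, up to length zero, by countably many Lipschitz graphs.
\item (Mattila and Melnikov \cite{mm}.) For every measure $\nu$, the limit $\lim_{r\to0}\Ca_r\nu(z)$ exists and is finite at $\Ha$-a.e.\ point of every Lipschitz graph.
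\item (Calder\'on \cite{calderon}, see also \cite{cmm}.) If $a\colon\mathbb R\to\mathbb R$ is $\delta$-Lipschitz and $\delta$ is small, the principal value operator with kernel
\[k_0(x,t):=\frac1{x-t+i(a(x)-a(t))}-\frac1{x-t}\]
has $L^2(\mathbb R)$ norm and weak $(1,1)$ norm at most $C\delta$. (Expand $k_0$ in Calder\'on commutators, the $n$-th of which has norm at most $(C\delta)^n$.)
\item (\cite[Chapter 19]{mattila}.) If $F\in L^\infty$ is analytic outside a compact set of finite length, then $DF$ is a measure and $F=F(\infty)+\Ca(DF)$.
\end{enumerate}

We also need two elementary facts. First, if $\nu_n\to\nu$ weak$^*$ in the dual of $C_0(\C)$, then $\Ca\nu_n\to\Ca\nu$ in $L^1_{\rm loc}$. Indeed, $1/z$ is the sum of a function in $C_0(\C)$ and a function of arbitrarily small $L^1$ norm. Second, let $h=\kappa+\Ca\nu$ with $\kappa\in\C$, and let $f\in L^\infty$ be analytic near $\infty$ with $f(\infty)=0$. If $D(fh)$ is a measure, then
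\begin{equation}\label{eq:mass}
D(fh)(\C)=\kappa f'(\infty).
\end{equation}
To see this, test with $\chi(\cdot/r)$, where $\chi\in C_c^\infty$ equals one near the origin. As $r\to\infty$, the contribution of $f\,\Ca\nu$ is $O(1/r)$ because $\int_{B(0,r)}|\Ca\nu|\,dA\le Cr\|\nu\|$.

\begin{lemma}\label{lem:weak}
For every measure $\tau$ and $\lambda>0$ one has $\gamma^*(\{(\Ca\tau)^\sharp\ge\lambda\})\le C\|\tau\|/\lambda$.
\end{lemma}
\begin{proof}
Splitting $\tau$ into its parts inside and outside $B(z,2r)$ gives
\[\frac1{\pi r^2}\int_{B(z,r)}|\Ca\tau|\,dA\le|\Ca_{2r}\tau(z)|+C\sup_{s>0}\frac{|\tau|(B(z,s))}{s}.\]
The set where the left hand side exceeds $\lambda/2$ for some $r$ is open and contains the set in question. By the $5r$-covering lemma, the set where the last term exceeds $\lambda/4$ is covered by discs of total radius at most $C\|\tau\|/\lambda$. Now apply (B), (C) and $\gamma(B)=r(B)$.
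\end{proof}

For a bounded set $E$, let $H(E)$ be the set of $f\in L^\infty$ with $\|f\|_\infty\le1$ which are analytic outside a compact subset of $E$ and vanish at $\infty$. Let $H^*(E)$ be the intersection of the weak$^*$ closures of $H(U)$ over all bounded open $U\supset E$. For $\varphi\in C_c^\infty(B)$, Vitushkin's localization operator is
\[T_\varphi f:=\Ca(\varphi Df)=\varphi f-\Ca(fD\varphi).\]
It satisfies $\|T_\varphi f\|_\infty\le Cr(B)\|\nabla\varphi\|_\infty\|f\|_\infty$ and $(T_\varphi f)'(\infty)=\langle Df,\varphi\rangle$.

\begin{lemma}\label{lem:outer}
The set $H^*(E)$ is closed under products and contains a function with $|f'(\infty)|\ge\gamma^*(E)$. For $f\in H^*(E)$, every disc $B$ and $\varphi\in C_c^\infty(B)$ one has
\begin{equation}\label{eq:local}
|\langle Df,\varphi\rangle|\le Cr(B)\|\nabla\varphi\|_\infty\,\gamma^*(E\cap B).
\end{equation}
\end{lemma}
\begin{proof}
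Each $H(U)$ is closed under products, and so is its closure because multiplication is separately weak$^*$ continuous. The closures are compact and directed downwards, and $f\mapsto f'(\infty)$ is continuous on each of them. This gives the first two claims.

Let $V\supset E\cap B$ be open, and choose a bounded open $U\supset E$ with $U\cap\supp\varphi\subset V$. For $g\in H(U)$ the function $T_\varphi g$ is analytic outside a compact subset of $V$. Hence $|\langle Dg,\varphi\rangle|\le Cr(B)\|\nabla\varphi\|_\infty\gamma(V)$. This inequality passes to weak$^*$ limits, and $V$ was arbitrary.
\end{proof}

\begin{lemma}\label{lem:scheme}
Let $f\in L^\infty$ be analytic near $\infty$ with $f(\infty)=0$ and $\|f\|_\infty\le1$, and let $M\ge1$. Suppose that for every disc $B$ a positive measure $\mu_B$ on $\overline B$ is given such that $\|\Ca\mu_B\|_\infty\le1$ and
\begin{equation}\label{eq:hyp}
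|\langle Df,\varphi\rangle|\le Mr(B)\|\nabla\varphi\|_\infty\|\mu_B\|\quad\text{for all }\varphi\in C_c^\infty(B).
\end{equation}
Then there are finite sums $g^\delta=\sum_Bc^\delta_B\,\Ca\mu_B$, for $\delta=1,\frac12,\frac13,\dots$, with the following properties.
\begin{enumerate}[\rm(a)]
\item Let $z\in\C$, and let $t_B$ be numbers with $|t_B|\le1$ and $t_B=\Ca\mu_B(z)$ whenever $z\notin\overline B$. Then $|\sum_Bc^\delta_Bt_B|\le CM$. In particular $\|g^\delta\|_\infty\le CM$.
\item Every weak$^*$ cluster point of $(g^\delta)$ equals $f$ at a.e.\ point $z$ for which $\sup\{\|\mu_B\|:B\subset B(z,r)\}=o(r)$ as $r\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Schwarz lemma, $\|\mu_B\|\le r(B)$. Put $w_B:=1$ on $\overline B$, and $w_B:=\min\{1,\|\mu_B\|/\dist(\cdot,B)\}$ elsewhere. Let $(z_j)$ enumerate $\delta\mathbb Z^2$ and take a partition of unity $\varphi_j\in C_c^\infty(B(z_j,\delta))$ with $\|\nabla\varphi_j\|_\infty\le C/\delta$. Set
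\[\theta_j:=\delta^{-1}\sup\{\|\mu_B\|:B\subset B(z_j,9\delta)\}\le9.\]
Let $\mathcal T_j$ be the convex balanced set of finite sums $\sum c_B\mu_B$ over discs $B\subset B(z_j,9\delta)$ such that $\sum|c_B|w_B\le1$ on $\C$ and $\sum|c_B|\|\mu_B\|\le\delta\sqrt{\theta_j}$. We claim that every complex polynomial $\ell$ of degree at most one satisfies
\begin{equation}\label{eq:moments}
|\langle Df,\varphi_j\ell\rangle|\le CM\sup_{\tau\in\mathcal T_j}\Big|\int\ell\,d\tau\Big|.
\end{equation}

If $\ell$ has no zero in $B(z_j,3\delta)$, normalize $\ell(z_j)=1$ and let $B=B(z_j,\delta)$. Then $|\ell-1|\le1/3$ on $\overline B$ and $\mu_B/3\in\mathcal T_j$, so \eqref{eq:moments} follows from \eqref{eq:hyp}.

Otherwise we may assume $\ell(z)=z-\zeta$ with $|\zeta-z_j|<3\delta$. Put $\rho_k:=2^{2-k}\delta$ for $k\ge0$. Fix a smooth $\chi$ which is one for $|z|\le6/5$ and zero for $|z|\ge7/5$, and let $\chi_k(z):=\chi((z-\zeta)/\rho_k)$. Then $\chi_0\varphi_j=\varphi_j$. For an absolute $I$, the function $\chi_k-\chi_{k+1}$ is a sum of $I$ smooth functions with gradient at most $C/\rho_k$, supported in discs $B_{k,i}$ of radius $\rho_k/2$ with centres on the circle $|z-\zeta|=\rho_k$. With $d_k:=\rho_k^{-1}\sum_i\|\mu_{B_{k,i}}\|\le I$, hypothesis \eqref{eq:hyp} gives, for every $n$,
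\begin{equation}\label{eq:annuli}
|\langle Df,\varphi_j\ell\rangle|\le CM\sum_{k<n}\rho_k^2d_k+CM\rho_n^2.
\end{equation}
Since the measures are positive, there are unimodular $c_{k,i}$ such that $\tau:=\sum_{k<n}\sum_ic_{k,i}\mu_{B_{k,i}}$ satisfies $\re\int\ell\,d\tau\ge\frac12\sum_{k<n}\rho_k^2d_k$.
For a given $z$, all but four values of $k$ satisfy $\dist(z,B_{k,i})\ge\rho_k/4$ for all $i$. Therefore
\[\sum_{k<n}\sum_iw_{B_{k,i}}\le4I+4\sum_{k<n}d_k,\qquad
\sum_{k,i}\|\mu_{B_{k,i}}\|\le I\sum_k\sqrt{\rho_k\theta_j\delta}\le C\delta\sqrt{\theta_j}.\]
Thus $\tau\in C\mathcal T_j$ as long as $\sum_{k<n}d_k\le1+I$. If $\sum_{k<n}d_k\ge1$ for some $n$, take the least such $n$; then $\rho_n^2\le\sum_{k<n}\rho_k^2d_k$. If there is no such $n$, let $n\to\infty$. In both cases \eqref{eq:annuli} yields \eqref{eq:moments}.

A convex balanced set $V\subset\C^2$ satisfies $\overline V\subset2V$. Hence \eqref{eq:moments} and separation in $\C^2$ provide $\tau_j\in CM\mathcal T_j$ such that $\varphi_jDf-\tau_j$ annihilates $1$ and $z$. We take $\tau_j=0$ if $\varphi_jDf=0$, which leaves $O(\delta^{-2})$ indices. Put $f_j:=T_{\varphi_j}f$, $g_j:=\Ca\tau_j$ and $g^\delta:=\sum_jg_j$. Then $f=\sum_jf_j$. As $f_j-g_j$ has a triple zero at $\infty$, the maximum principle gives
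\[|f_j(z)-g_j(z)|\le CM\min\{1,\delta^3|z-z_j|^{-3}\}\quad\text{a.e.}\]

To prove (a), call $j$ near if $|z-z_j|\le10\delta$, and far otherwise. There are at most $C$ near indices, and each contributes at most $CM$ because $|t_B|\le w_B(z)$. The far indices contribute the value at $z$ of
\[\sum_{\rm far}g_j=f-\sum_{\rm near}f_j-\sum_{\rm far}(f_j-g_j).\]
The left hand side is continuous near $z$, and the right hand side is a.e.\ bounded by $CM$.

To prove (b), let $\psi\in C_c^\infty$, $\Psi:=\Ca\psi$ and $\Psi_j(z):=\Psi(z)-\Psi(z_j)-\partial\Psi(z_j)(z-z_j)$. On $B(z_j,9\delta)$ one has $|\Psi_j|/\delta+|\nabla\Psi_j|\le C|\psi(z_j)|+O(\delta)$. By \eqref{eq:hyp} and $\|\tau_j\|\le CM\delta\sqrt{\theta_j}$,
\[\Big|\int(f_j-g_j)\psi\,dA\Big|=|\langle\varphi_jDf-\tau_j,\Psi_j\rangle|\le CM\delta^2\sqrt{\theta_j}\,\big(|\psi(z_j)|+O(\delta)\big).\]
Let $\theta^\delta$ equal $\theta_j$ on the square of side $\delta$ centred at $z_j$. Summing over $j$ gives
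\[\Big|\int(f-g^\delta)\psi\,dA\Big|\le CM\int|\psi|\sqrt{\theta^\delta}\,dA+O(\delta).\]
By Fatou's lemma, every cluster point $g$ satisfies $|f-g|\le CM\limsup_\delta\sqrt{\theta^\delta}$ a.e. The right hand side vanishes at the points described in (b).
\end{proof}

Let $\Gamma$ be a Lipschitz graph with unit normal $\n$, viewed as a complex number. We say that $u\in L^1_{\rm loc}$ has one-sided limits $u^\pm(z)$ at $z\in\Gamma$ if, as $r\to0$, the functions $\zeta\mapsto u(z+r\zeta)$ converge in $L^1_{\rm loc}$ to the function which equals $u^\pm(z)$ on the half plane $\pm\re(\zeta\,\overline{\n(z)})>0$. If $u$ and a bounded function $F$ have one-sided limits, then $(Fu)^\pm=F^\pm u^\pm$. The next lemma is a form of the Plemelj formula.

\begin{lemma}\label{lem:jump}
Let $u\in L^1_{\rm loc}$ be such that $Du$ is a measure. Then $u^\pm$ exist $\Ha$-a.e.\ on $\Gamma$. The part of $Du$ which is absolutely continuous with respect to $\Ha|_\Gamma$ has density $\frac{\n}{2\pi}(u^+-u^-)$.
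\end{lemma}
\begin{proof}
Subtracting an entire function, we may assume $u=\Ca\tau$. Let $b$ be the density in question, and put $\tau_r(S):=\tau(z+rS)/r$. By differentiation of measures and (E), $\Ha$-a.e.\ $z\in\Gamma$ has the following properties. The measures $\tau_r$ and $|\tau_r|$ converge vaguely to $b(z)\Ha|_T$ and $|b(z)|\Ha|_T$, where $T$ is the line through $0$ orthogonal to $\n(z)$. Further, $|\tau|(B(z,r))\le C_zr$ for all $r$, and $\Ca_r\tau(z)$ converges to some $v$. For $|\zeta|\le N/2$ one has
\[u(z+r\zeta)=\Ca(\tau_r|_{B(0,N)})(\zeta)+\Ca_{Nr}\tau(z)+O(C_z|\zeta|/N).\]
Let $r\to0$ and then $N\to\infty$. The functions $\Ca(\Ha|_{T\cap B(0,N)})$ tend in $L^1_{\rm loc}$ to $\pm\pi\overline{\n(z)}$ on the two half planes. Hence $u^\pm(z)=v\pm\pi\overline{\n(z)}\,b(z)$.
\end{proof}

The two sides of a compact subset of $\Gamma$ can be separated by analytic functions with no loss in norm.

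\begin{lemma}\label{lem:sides}
Let $L\subset\Gamma$ be compact. There is a countable family of functions $F$, analytic outside $L$ with $\|F\|_\infty\le1$, such that for $\Ha$-a.e.\ $z\in L$ the pairs $(F^+(z),F^-(z))$ are dense in the closed unit bidisc.
\end{lemma}
\begin{proof}
The one-sided limits exist by (G) and Lemma \ref{lem:jump}. It is enough to prove the following claim. For every $N$ and every compact $L'\subset L$ of positive length there is $F$ as above such that, on a subset of $L'$ of positive length, $F^+$ and $F^-$ lie in the open unit disc at hyperbolic distance at least $N$. Indeed, exhaustion then gives countably many functions for which these distances are unbounded at $\Ha$-a.e.\ point of $L$. A pair of points in the disc can be mapped to any pair at smaller distance by an element of the unit ball of the disc algebra. So it remains to compose with a countable dense subset of that ball.

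Let $\delta$ be small. A Lipschitz function agrees with a $C^1$ function outside a set of small measure. After shrinking $L'$ and rotating, we may thus assume $L'=\{t+ia(t):t\in S\}$, where $a$ is $\delta$-Lipschitz and $S$ is compact with Lebesgue measure $|S|>0$. The normals of the old and the new graph agree up to sign $\Ha$-a.e.\ on $L'$. For $z=x+i(a(x)+y)$ with $y\ne0$, put
\[k(z,t):=\frac1{z-t-ia(t)}-\frac1{x+iy-t}.\]
Let $T_0g(t):=\mathrm{p.v.}\int k_0(x,t)g(x)\,dx$, and let $g_z$ be the uniform probability density on $[x-|y|,x+|y|]$. Then
\[\|k(z,\cdot)-T_0g_z\|_{L^1(\mathbb R)}\le C\delta.\]
On $|t-x|\le2|y|$ this follows from $|k(z,t)|\le C\delta/|y|$ and the $L^2$ bound in (F). Elsewhere both functions differ from $k_0(x,t)$ by at most $C\delta|y|/|x-t|^2$. The weak type bound in (F) now gives an absolute $C_0$ such that
\[\Big|\Big\{t:\Big|\sum_jc_jk(z_j,t)\Big|>\lambda\Big\}\Big|\le\frac{C_0\delta}\lambda\]
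for finitely many points $z_j$ off the graph and $\sum_j|c_j|\le1$.

Consider the convex, weakly compact set of $b\in L^2(S)$ with $0\le b\le1$ and $\int b\,dt\ge|S|/2$. With $\lambda=2C_0\delta/|S|$, it contains the indicator function $b$ of $S\cap\{|\sum_jc_jk(z_j,\cdot)|\le\lambda\}$, for which $|\sum_jc_j\int k(z_j,t)b(t)\,dt|\le2C_0\delta$. By the minimax theorem and compactness, it contains a single $b$ with $|\int k(z,t)b(t)\,dt|\le2C_0\delta$ for all $z$ off the graph. The function
\[w(z):=\int_S\frac{b(t)\,dt}{z-t-ia(t)}\]
is analytic outside $L'$ and satisfies
\[|\im w(z)+\pi\operatorname{sign}(y)\,(P_{|y|}*b)(x)|\le2C_0\delta,\]
where $P$ is the Poisson kernel. Let $\beta:=\|b\|_\infty\ge1/2$. Then $|\im w|\le\pi\beta+2C_0\delta$. Nontangential convergence of Poisson integrals gives $|\im w^\pm\pm\pi b|\le2C_0\delta$ at $\Ha$-a.e.\ point of $L'$. Where $b>\beta-\delta$, the values $w^+$ and $w^-$ are therefore within $C\delta$ of opposite edges of the strip $\{|\im\zeta|<\pi\beta+3C_0\delta\}$. Their hyperbolic distance in this strip exceeds $N$ if $\delta$ is small. Composing $w$ with a conformal map of the strip onto the disc proves the claim.
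\end{proof}

We can now state the closedness result. One should think of $h$ as a limit of hedges and of $\sigma$ as the limit of their costs.

\begin{proposition}\label{prop:closed}
Let $(E_n)$ be an increasing sequence of Borel sets with bounded union $E$. Let $h=\kappa+\Ca\nu$, let $\sigma$ be a positive measure, and let $M\ge1$. Assume the following for every $n$.
\begin{enumerate}[\rm(i)]
\item If $F\in L^\infty$ is analytic outside a compact subset of $E_n$ of finite length, then $|D(Fh)|\le\|F\|_\infty\,\sigma$.
\item For every $\varphi\in C_c^\infty$ with $0\le\varphi\le1$ and every $\eta>0$, there is a measure $\tau$ with $\|\tau\|\le M\sigma(\supp\varphi)+\eta$ and $\Ca\tau=\varphi h$ a.e.\ on an open set containing $E_n$.
\end{enumerate}
Then $|D(fh)|\le\sigma$ for all $f\in H^*(E\cup Z)$, where $Z$ is any bounded set with $\gamma^*(Z)=0$.
\end{proposition}
\begin{proof}
Taking $F=1$ in (i) shows $|\nu|\le\sigma$. For $\varepsilon>0$ put $E^\varepsilon:=E\cap\{h^\sharp>\varepsilon\}$.

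\smallskip\noindent\emph{Step 1: On $E^\varepsilon$, outer capacity is dominated by $\sigma$.} We show that
\begin{equation}\label{eq:dom}
\gamma^*(S)\le CM\varepsilon^{-1}\sigma(S)\quad\text{for all Borel sets }S\subset E^\varepsilon.
\end{equation}
By (B) we may split $S$ along the sets $E_n\setminus E_{n-1}$ and assume $S\subset E_n$. Given a disc $B$, apply (ii) with $\varphi=1$ on $B$ and $\supp\varphi\subset2B$. Then $(\Ca\tau)^\sharp>\varepsilon$ on $S\cap B$, so Lemma \ref{lem:weak} gives $\gamma^*(S\cap B)\le CM\varepsilon^{-1}\sigma(2B)$. A bounded open set $V\supset S$ is covered by countably many Whitney discs $B$ whose doubles lie in $V$ and have bounded overlap. Hence $\gamma^*(S)\le CM\varepsilon^{-1}\sigma(V)$ by (B), and \eqref{eq:dom} follows.

\smallskip\noindent\emph{Step 2: Up to a null set, $E^\varepsilon$ is rectifiable.}
Consider the compact sets $L$ which lie in some $E_n$ and in some Lipschitz graph, and which satisfy $\sigma|_L\ll\Ha$ and $\sigma(L)>0$. Choose a maximal pairwise disjoint family of them. It is countable, say $L_1,L_2,\dots$, and may be finite or empty. Put $R:=\bigcup_iL_i$ and $R_k:=\bigcup_{i\le k}L_i$. We claim that
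\begin{equation}\label{eq:null}
\gamma^*(E^\varepsilon\setminus R)=0.
\end{equation}
By (B), \eqref{eq:dom} and inner regularity of $\sigma$, it suffices to show $\gamma(K)=0$ for compact $K\subset(E_n\cap E^\varepsilon)\setminus R$. Suppose $\gamma(K)>0$. By (A), $K$ carries a positive measure $\mu\ne0$ with linear growth and finite curvature. Applying (A) to small multiples of restrictions of $\mu$, we see that sets of positive $\mu$-measure have positive capacity. Hence $\mu\ll\sigma$ by \eqref{eq:dom}. Also $\mu\ll\Ha$ by linear growth.

Suppose that $\mu(\Gamma)>0$ for a Lipschitz graph $\Gamma$. Remove from $K\cap\Gamma$ a set of length zero which carries the singular part of $\sigma|_\Gamma$. What remains contains a compact set $L$ with $\mu(L)>0$. Then $\sigma(L)>0$, contrary to maximality. So $\mu$ vanishes on Lipschitz graphs.

For $\theta>0$ let $S:=\{z:\limsup_{r\to0}\mu(B(z,r))/r>\theta\}$. Then $\Ha|_S\le C\mu/\theta$, see \cite[Theorem 6.9]{mattila}. Thus (D) applies to $S$, and $\mu(S)=0$. By Egorov's theorem we may replace $\mu$ by a nonzero restriction such that $\sup_z\mu(B(z,r))=o(r)$.

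Fix $\lambda>0$ and partition $\C$ into squares $Q$ of side $s$. For small $s$, each $\lambda\mu|_Q$ has linear growth. Moreover, $\sum_Qc^2(\mu|_Q)\to0$ as $s\to0$ by dominated convergence. So for small $s$, the squares with $\lambda^2c^2(\mu|_Q)\le\mu(Q)/2$ carry at least half of the mass of $\mu$. For such a square, restrict $\lambda\mu$ to a compact subset of $K\cap Q$ with $\mu$-measure at least $\mu(Q)/2$. Then (A) gives $\gamma(K\cap Q)\ge c\lambda\mu(Q)$. Summing and using \eqref{eq:dom}, we obtain $\lambda\|\mu\|\le CM\varepsilon^{-1}\sigma(K)$. This fails for large $\lambda$, which proves \eqref{eq:null}.

\smallskip\noindent\emph{Step 3: Cutting the plane along $R$.}
Choose a graph, and hence a normal $\n$, for each $L_i$. Let $X$ be the disjoint union of $\C\setminus R$ and two copies $R^+,R^-$ of $R$, with projection $p\colon X\to\C$. Define
\[m:=\nu\ \text{ on }\C\setminus R,\qquad m:=\pm\frac{\n}{2\pi}\,h^\pm\,\Ha\ \text{ on }R^\pm.\]
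For each function $F$ given by Lemma \ref{lem:sides} for $L_i$, assumption (i) and Lemma \ref{lem:jump} show that $|F^+h^+-F^-h^-|\le2\pi\,d\sigma/d\Ha$ holds $\Ha$-a.e.\ on $L_i$. The supremum of the left hand side over these countably many $F$ is $|h^+|+|h^-|$. Hence $m$ is a finite measure and
\begin{equation}\label{eq:cost}
p_*|m|\le\sigma.
\end{equation}

Let $F\in L^\infty$ be analytic outside some $R_k$. Define $\tilde F:=F$ on $\C\setminus R$ and $\tilde F:=F^\pm$ on $R^\pm$. Then
\begin{equation}\label{eq:graph}
D(Fh)=p_*(\tilde Fm).
\end{equation}
Indeed, $D(Fh)=F\nu$ outside $R_k$, and thus outside $R$. On each $L_i$ one has $D(Fh)\ll\sigma\ll\Ha$ by (i), so that $D(Fh)$ is given there by Lemma \ref{lem:jump}.

\smallskip\noindent\emph{Step 4: An algebra of functions with boundary values.}
Let $W:=\{h\ne0\}$. We work in the algebra $L^\infty(W)\times L^\infty(|m|)$ with its weak$^*$ topology. Let $\mathcal G$ be the closed subspace of all pairs $(F,\tilde F)$ which satisfy \eqref{eq:graph}. The pairs from Step 3 form a unital algebra $\mathcal R\subset\mathcal G$. Put
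\[\mathcal G':=\{b:\mathcal Rb\subset\mathcal G\},\qquad\mathcal A:=\{a:a\mathcal G'\subset\mathcal G'\}.\]
Then $\mathcal G'$ is a closed subspace containing $1$, $\mathcal A$ is a closed algebra, and $\mathcal R\subset\mathcal A\subset\mathcal G'\subset\mathcal G$. Every $a$ with $a\mathcal G\subset\mathcal G$ belongs to $\mathcal A$.

An element of $\mathcal A$ is determined by its first component. To see this, let $(0,\tilde G)\in\mathcal G'$, so that $p_*(\tilde F\tilde Gm)=0$ for all $(F,\tilde F)\in\mathcal R$. The choice $F=1$ gives $\tilde Gm=0$ on $\C\setminus R$. Write $\tilde G^\pm$ for the values of $\tilde G$ on $R^\pm$. Then $F^+\tilde G^+h^+=F^-\tilde G^-h^-$ holds $\Ha$-a.e.\ on $L_i$, and Lemma \ref{lem:sides} forces $\tilde G^\pm h^\pm=0$. Hence $\tilde G=0$ in $L^\infty(|m|)$.

\smallskip\noindent\emph{Step 5: The algebra is large in every disc.}
We claim that for every disc $B$ there are a positive measure $\mu_B$ on $\overline B$ and a pair $(\Ca\mu_B,\tilde F_B)\in\mathcal A$ with
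\begin{equation}\label{eq:blocks}
\begin{gathered}
\|\mu_B\|=c\,\gamma^*(E\cap B),\qquad\|\Ca\mu_B\|_\infty\le1,\qquad|\tilde F_B|\le1,\\
\tilde F_B=(\Ca\mu_B)\circ p\quad\text{outside }p^{-1}(\overline B).
\end{gathered}
\end{equation}
Fix $t\in\mathbb N$ and put $\varepsilon:=1/(2t)$. Consider the penalized problem
\[v:=\sup\Big\{\int(1-t|h|)\psi\,dA:0\le\psi\in C_c^\infty(B),\ \|\Ca\psi\|_\infty\le1\Big\}.\]
Every such $\psi$ has integral at most $r(B)$, so $0\le v\le r(B)$. By the Hahn--Banach sandwich theorem in $C_0(\C)$, there is a measure $\tau$ with $\|\tau\|\le v$ and
\[\int(1-t|h|)\psi\,dA\le\re\int\Ca\psi\,d\tau=-\re\int\psi\,\Ca\tau\,dA\]
for all $0\le\psi\in C_c^\infty(B)$. Thus $|\Ca\tau|\ge1-t|h|$ a.e.\ on $B$, and $(\Ca\tau)^\sharp\ge1/2$ on $B\cap\{h^\sharp\le\varepsilon\}$. By Lemma \ref{lem:weak} this set has outer capacity at most $Cv$. Choose an admissible $\psi_t$ with value at least $v/2$. Then
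\[\int\psi_t\,dA\ge c\,\gamma^*(B\cap\{h^\sharp\le\varepsilon\})\quad\text{and}\quad\int|h|\psi_t\,dA\le r(B)/t.\]

On the other hand, $\gamma^*(E^\varepsilon\setminus R_k)\to0$ as $k\to\infty$, by \eqref{eq:dom}, \eqref{eq:null} and (B). By (B) and (A), some $R_k\cap\overline B$ therefore carries a positive measure $\mu_t$ with $\|\Ca\mu_t\|_\infty\le1$ and $\|\mu_t\|\ge c\,\gamma^*(E^\varepsilon\cap B)$. Using (B) once more,
\[\int\psi_t\,dA+\|\mu_t\|\ge c\,\gamma^*(E\cap B).\]

Let $a_t:=(\Ca\psi_t,(\Ca\psi_t)\circ p)$, and let $b_t\in\mathcal R$ be the pair associated with $\Ca\mu_t$. Along a subsequence, $a_t\to a$ and $b_t\to b$, and the measures $\frac12(\psi_t\,dA+\mu_t)$ converge weak$^*$ to some $\mu_B$. Clearly $b\in\mathcal A$. Since $\Ca\psi_t$ is smooth, every $(G,\tilde G)\in\mathcal G$ satisfies
\[D(\Ca\psi_t\,Gh)=p_*\big(((\Ca\psi_t)\circ p)\,\tilde Gm\big)+Gh\psi_t\,dA.\]
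The last term tends to zero in norm. Hence $a\mathcal G\subset\mathcal G$, and $a\in\mathcal A$. The Cauchy transforms converge weak$^*$ in $L^\infty$, and pointwise outside $\overline B$. So $\frac12(a+b)$ satisfies \eqref{eq:blocks}, with $\|\mu_B\|\ge c\,\gamma^*(E\cap B)$. Multiplying by a number in $[0,1]$ gives equality.

\smallskip\noindent\emph{Step 6: Removing the constant.}
We first check that
\begin{equation}\label{eq:thin}
\gamma^*(E\cap B(z,r))=o(r)\quad\text{for a.e. }z\in W.
\end{equation}
Almost every $z\in W$ is a Lebesgue point of $h$ with $\sigma(B(z,r))=O(r^2)$. For such $z$ put $\varepsilon:=|h(z)|/2$. By \eqref{eq:dom}, $\gamma^*(E^\varepsilon\cap B(z,r))=O(r^2)$. Take $\varphi\in C_c^\infty(B(z,2r))$ equal to one on $B(z,r)$ with $\|\nabla\varphi\|_\infty\le C/r$. Then $\varphi(h-h(z))=\Ca\tau$ for $\tau:=\varphi\nu+(h-h(z))D\varphi\,dA$, and $\|\tau\|=o(r)$. On $B(z,r)\cap\{h^\sharp\le\varepsilon\}$ one has $(\Ca\tau)^\sharp\ge\varepsilon$. Lemma \ref{lem:weak} and (B) give \eqref{eq:thin}.

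Now let $f\in H^*(E\cup Z)$. By \eqref{eq:local} and (B), the measures in \eqref{eq:blocks} satisfy the hypothesis of Lemma \ref{lem:scheme} with an absolute constant. By part (a) of that lemma, the pairs $\sum_Bc_B^\delta(\Ca\mu_B,\tilde F_B)\in\mathcal A$ are bounded by $C$. By part (b) and \eqref{eq:thin}, a cluster point has first component $f|_W$. Thus every $f\in H^*(E\cup Z)$ has a partner $\tilde f$ with $(f,\tilde f)\in\mathcal A$ and $\|\tilde f\|_\infty\le C$.

For every $k$, the power $f^k$ lies in $H^*(E\cup Z)$ by Lemma \ref{lem:outer}. Since $\mathcal A$ is an algebra and partners are unique, the partner of $f^k$ is $\tilde f^k$. Hence $\|\tilde f\|_\infty^k\le C$ for all $k$, that is, $\|\tilde f\|_\infty\le1$. Finally, \eqref{eq:graph} and \eqref{eq:cost} give $|D(fh)|\le p_*|m|\le\sigma$.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

We recall the duality for a bounded open set $U$:
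\begin{equation}\label{eq:open}
\gamma(U)=\min\{\|\nu\|:1+\Ca\nu=0\text{ a.e.\ on }U\}.
\end{equation}
For $\psi\in C_c^\infty(U)$ one has $|\int\psi\,dA|\le\gamma(U)\|\Ca\psi\|_\infty$. The Hahn--Banach theorem in $C_0(\C)$ gives $\nu$ with $\|\nu\|\le\gamma(U)$ and $\int\psi\,dA=\int\Ca\psi\,d\nu=-\int\psi\,\Ca\nu\,dA$ for all such $\psi$. This $\nu$ is admissible. Conversely, suppose that $h=1+\Ca\nu$ vanishes a.e.\ on $U$, so that $|\nu|(U)=0$. If $F\in L^\infty$ is analytic outside a compact set $L\subset U$, then
\begin{equation}\label{eq:leibniz}
D(Fh)=F\nu,
\end{equation}
since this holds on both $U$ and $\C\setminus L$. Together with \eqref{eq:mass} this gives $\gamma(U)\le\|\nu\|$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z$ be a bounded set with $\gamma^*(Z)=0$. We prove
\begin{equation}\label{eq:below}
\gamma^*\Big(Z\cup\bigcup_nE_n\Big)\le\lim_n\gamma^*(E_n)=:\alpha.
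\end{equation}
For $Z=\emptyset$ this gives the first assertion, since $\gamma^*$ is monotone.

Choose open sets $U_n\supset E_n$, all inside one disc, with $\gamma(U_n)\le\alpha+1/n$. The Borel sets $E_n':=\bigcap_{k\ge n}U_k\supset E_n$ increase to a bounded set $E'$. By \eqref{eq:open} there are functions $h_k=1+\Ca\nu_k$ which vanish a.e.\ on $U_k$, with $\|\nu_k\|\le\alpha+1/k$. Along a subsequence, $\nu_k\to\nu$ and $|\nu_k|\to\sigma$ weak$^*$. Then $|\nu|\le\sigma$, $\|\sigma\|\le\alpha$, and $h_k\to h:=1+\Ca\nu$ in $L^1_{\rm loc}$.

We verify the assumptions of Proposition \ref{prop:closed} for $(E_n')$. If $F\in L^\infty$ is analytic outside a compact subset of $E_n'$, then $|D(Fh_k)|\le\|F\|_\infty|\nu_k|$ for $k\ge n$ by \eqref{eq:leibniz}. Passing to the limit gives (i). For (ii), consider
\[\tau_k:=D(\varphi(h-h_k))=\varphi(\nu-\nu_k)+(h-h_k)D\varphi\,dA.\]
For $k\ge n$ one has $\Ca\tau_k=\varphi(h-h_k)=\varphi h$ a.e.\ on $U_k\supset E_n'$. Moreover, $\limsup_k\|\tau_k\|\le2\sigma(\supp\varphi)$ along the subsequence. So (ii) holds with $M=2$.

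By Lemma \ref{lem:outer} there is $f\in H^*(E'\cup Z)$ with $|f'(\infty)|\ge\gamma^*(E'\cup Z)$. Proposition \ref{prop:closed} and \eqref{eq:mass} yield
\[\gamma^*(E'\cup Z)\le|D(fh)(\C)|\le\|\sigma\|\le\alpha,\]
which proves \eqref{eq:below}.

On the subsets of a closed disc, $\gamma^*$ is thus finite, monotone and continuous along increasing sequences. By definition it is outer regular on compact sets. Choquet's capacitability theorem (\cite{choquet}, \cite[Theorem 30.13]{kechris}) states that such a set function satisfies $\gamma^*(E)=\sup\{\gamma^*(K):K\subset E\text{ compact}\}$ for every Suslin set $E$. As $\gamma^*(K)=\gamma(K)$, the supremum is $\gamma(E)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inner}]
The union is a Suslin set. By Theorem \ref{thm:main}, $\gamma(E)=\gamma^*(E)=\lim_n\gamma^*(E_n)=\lim_n\gamma(E_n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dual}]
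By \eqref{eq:open}, with $\nu$ replaced by $-\nu$, the infimum equals $\gamma^*(E)$. Now apply Theorem \ref{thm:main}.
\end{proof}

\section{Analytic capacity equals Cauchy capacity}\label{sec:cauchy}

The Cauchy capacity of a compact set $K$ is
\[\gamma_c(K):=\sup\{|\tau(\C)|:\supp\tau\subset K,\ |\Ca\tau|\le1\text{ on }\C\setminus K\}.\]
Clearly $\gamma_c\le\gamma$. The extremal function for $\gamma(K)$ need not be the Cauchy transform of a measure, see \cite{younsi}. We show that it can nevertheless be approximated by such transforms with no increase in norm.

\begin{theorem}\label{thm:cauchy}
Let $K$ be compact, and let $f$ be analytic on $\C\setminus K$ with $|f|\le1$ and $f(\infty)=0$. Then there are measures $\tau_n$ on $K$ such that $|\Ca\tau_n|\le1$ a.e.\ on $\C$ and $\Ca\tau_n\to f$ locally uniformly on $\C\setminus K$. In particular,
\[\gamma_c(K)=\gamma(K).\]
\end{theorem}
\begin{proof}
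Extend $f$ by zero on $K$. Let $\mathcal S$ be the space of those Cauchy transforms of measures on $K$ which belong to $L^\infty$. By the mean value property, every continuous linear functional on the Fr\'echet space of analytic functions on $\C\setminus K$ is given by some $g\in C_c^\infty(\C\setminus K)$. By separation, it suffices to assume $|\int Fg\,dA|\le\|F\|_\infty$ for all $F\in\mathcal S$ and to prove $|\int fg\,dA|\le1$.

Extend this functional from $\mathcal S$ to a functional $\Lambda$ on $L^\infty$ with $\|\Lambda\|\le1$. Let $\sigma_0$ be the positive measure which represents its modulus $|\Lambda|$ on $C_0(\C)$. Then $\|\sigma_0\|\le1$. Put $\sigma:=\sigma_0+|g|\,dA$. For $F\in L^\infty$ define a measure $\nu_F$ by
\[\int\varphi\,d\nu_F=\Lambda(\varphi F)-\int\varphi Fg\,dA\quad\text{for }\varphi\in C_0(\C).\]
Then $|\nu_F|\le\|F\|_\infty\sigma$. Let $\nu:=\nu_1$ and $h:=\Ca\nu$. We verify the assumptions of Proposition \ref{prop:closed} with $E_n=K$.

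Let $F\in\mathcal S$ and $\varphi\in C_c^\infty$. Then $T_\varphi F=\varphi F-\Ca(FD\varphi)$ lies in $\mathcal S$, and $\Ca(FD\varphi)\in C_0(\C)$. Therefore
\[\int\varphi\,d\nu_F=\int\Ca(FD\varphi)\,d\nu=-\int FhD\varphi\,dA,\]
that is, $D(Fh)=\nu_F$. This also holds for constant $F$, so
\begin{equation}\label{eq:S}
|D(Fh)|\le\|F\|_\infty\,\sigma\quad\text{for all }F\in\mathcal S+\C.
\end{equation}
In view of (G), this contains (i).

If $\psi\in L^\infty$ vanishes outside $K$, then $\Ca\psi\in\mathcal S\cap C_0(\C)$ and $\int\psi h\,dA=-\int\Ca\psi\,d\nu=0$. Hence $h=0$ a.e.\ on $K$. By (A), choose positive measures $\mu_B$ on $K\cap\overline B$ with $\|\Ca\mu_B\|_\infty\le1$ and $\|\mu_B\|\ge c\,\gamma(K\cap\overline B)$. By \eqref{eq:local} and Lemma \ref{lem:scheme}, every $F\in H(K)$ agrees outside $K$ with a weak$^*$ limit of functions in $\mathcal S$ of norm at most $C$. So \eqref{eq:S} gives, for $\varphi\in C_c^\infty$ with $0\le\varphi\le1$,
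\[\Big|\int FhD\varphi\,dA\Big|\le C\sigma(\supp\varphi)\quad\text{for all }F\in H(K).\]
Let $\eta>0$. By weak$^*$ compactness, the same estimate with $\eta$ added on the right holds on $H(U)$ for some bounded open $U\supset K$. Apply the Hahn--Banach theorem to the functions $\Ca\psi$ with $\psi\in C_c^\infty(U)$. This gives a measure $\tau'$ with $\|\tau'\|\le C\sigma(\supp\varphi)+\eta$ and $\Ca\tau'=\Ca(hD\varphi)$ a.e.\ on $U$. Since $\varphi h=\Ca(\varphi\nu)+\Ca(hD\varphi)$, the measure $\tau:=\varphi\nu+\tau'$ satisfies (ii).

Proposition \ref{prop:closed} now gives $|D(fh)|\le\sigma$. On $K$ one has $g=0$ and $\sigma=\sigma_0$. Outside $K$ one has $D(fh)=f\nu$ and $|\nu+g\,dA|\le\sigma_0$. Thus $|D(fh)+fg\,dA|\le\sigma_0$ on all of $\C$. By \eqref{eq:mass} with $\kappa=0$, the measure $D(fh)$ has total mass zero. Hence $|\int fg\,dA|\le\|\sigma_0\|\le1$, which proves the first assertion. Integrating over a large circle shows $\tau_n(\C)\to f'(\infty)$, so $\gamma_c(K)\ge\gamma(K)$.
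\end{proof}

\begin{remark}
Combining Theorem \ref{thm:cauchy} with Corollary \ref{cor:dual} gives a duality in which both sides involve only measures. For every bounded Suslin set $E$,
\begin{align*}
&\sup\{|\tau(\C)|:\supp\tau\subset E,\ |\Ca\tau|\le1\text{ a.e.}\}\\
&\qquad=\inf\{\|\nu\|:\Ca\nu=1\text{ a.e.\ on an open set containing }E\}.
\end{align*}
\end{remark}

\section{Null sets and sets of $\sigma$-finite length}\label{sec:null}

By (B), adding a set of capacity zero changes the capacity by at most a bounded factor. We show that it does not change it at all. Recall that a Borel set $E$ of $\sigma$-finite length is the disjoint union of Borel sets $E_r$ and $E_u$, where $E_r$ is covered by countably many Lipschitz graphs and $E_u$ meets every Lipschitz graph in length zero, see \cite[Chapter 15]{mattila}. David's theorem \cite{david} states that a compact set of finite length with the latter property has analytic capacity zero.

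\begin{proposition}
Let $E$ and $Z$ be bounded Suslin sets with $\gamma(Z)=0$. Then $\gamma(E\cup Z)=\gamma(E)$. If $E$ is a Borel set of $\sigma$-finite length, then
\[\gamma(E)=\gamma(E_r)=\sup_K\gamma(K),\]
where $K$ ranges over the compact subsets of $E$ which lie in a finite union of Lipschitz graphs.
\end{proposition}
\begin{proof}
By Theorem \ref{thm:main}, $\gamma$ and $\gamma^*$ agree on $Z$, $E$ and $E\cup Z$. The first claim therefore follows from \eqref{eq:below} with $E_n=E$.

The set $E_u$ is a countable union of Borel sets of finite length, so $\gamma(E_u)=0$ by David's theorem and (B). Hence $\gamma(E)=\gamma(E_r)$. If the graphs $\Gamma_1,\Gamma_2,\dots$ cover $E_r$, then Corollary \ref{cor:inner} gives $\gamma(E_r)=\lim_n\gamma(E_r\cap(\Gamma_1\cup\dots\cup\Gamma_n))$. This proves the last equality.
\end{proof}

\end{document}
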